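\documentclass[fleqn]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newenvironment{proof}[1][Proof]{\noindent{\bf #1.} }{\hfill$\square$\medskip}
\newcommand{\Diff}{\mathrm{Diff}^1(M)}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title{\bf An asymptotic closing lemma and\\ the density of stable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}

We prove that, for a $C^1$-generic diffeomorphism of a closed manifold, the
stable manifolds of the periodic orbits have dense union. This conjecture of
Bonatti was known far from homoclinic tangencies. We deduce it from an
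asymptotic closing lemma: any point can be put on the stable manifold of a
hyperbolic periodic orbit by a $C^1$-small perturbation. The proof applies two
tools with analogues in the random Conley theory to the derivative cocycle, namely chains that
jump only in the fibres and tolerances that depend on the base point.

\section{Introduction and main result}

Much of the theory of dynamical systems tries to describe all orbits by means of
the periodic ones. We begin by recalling how far this has gone for generic
diffeomorphisms.

Let $M$ be a closed Riemannian manifold and let $\Diff$ be the space of its $C^1$
diffeomorphisms. An {\em $\epsilon$-chain} of $f\in\Diff$ is a sequence $(x_k)$
with $d(f(x_k),x_{k+1})<\epsilon$. A {\em pre-attractor} is an open set $U$ with
$f(\overline U)\subset U$. Conley's theory \cite{Con} rests on the observation
that the points reached by the $\epsilon$-chains from a given point form a
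pre-attractor. Perturbation lemmas turn chains into orbits. After Pugh's closing
lemma \cite{Pu} and Hayashi's connecting lemma \cite{Ha}, Bonatti and Crovisier
\cite{BC} showed that for generic $f$ the periodic points are dense in the chain
recurrent set. Crovisier \cite{Cr1} showed that for generic $f$ every chain
transitive set is a Hausdorff limit of periodic orbits.

A point outside the chain recurrent set cannot be made periodic, but one can hope
to make it asymptotically periodic. This leads to the following statement, called
Bonatti's conjecture in \cite{Ya}:
\begin{quote}
{\em For generic $f\in\Diff$, the union of the stable manifolds of the periodic
orbits is dense in $M$.}
\end{quote}
The corresponding perturbation problem is raised in \cite{Cr1}, under the name of
asymptotic closing lemma. Density is classical for Axiom A diffeomorphisms, and
Yang \cite{Ya} proved the conjecture far from homoclinic tangencies. As far as we
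know, the general case has remained open. There are locally generic
diffeomorphisms with Lyapunov stable chain classes that contain no periodic point
\cite{BD}. The closing lemma gives periodic orbits near such a class, but it
gives no control of their stable manifolds, and a second perturbation aimed at
such an orbit may destroy it.

Write $\Gamma_f(x)$ for the closure of the forward orbit of $x$, $\omega(x)$ for
its $\omega$-limit set, and $d_H$ for the Hausdorff distance. Our main results
are the following.

\begin{theorem}\label{main}{\rm\bf (Asymptotic closing lemma).}
Suppose that all periodic orbits of $f\in\Diff$ are hyperbolic. Let $x\in M$, let
$\Lambda$ be a minimal subset of $\omega(x)$, let $\mathcal U$ be a neighbourhood
of $f$ and let $\epsilon>0$. Then there are $g\in\mathcal U$ and a hyperbolic
periodic orbit $P$ of $g$, contained in the $\epsilon$-neighbourhood of
$\Lambda$, such that
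\[
x\in W^s(P,g),\qquad d_H(\Gamma_g(x),\Gamma_f(x))\le\epsilon .
\]
\end{theorem}

The hypothesis on $f$ is generic by the Kupka--Smale theorem. Hence, for
{\em every} $f$ and every $x$, an arbitrarily $C^1$-small perturbation puts $x$
on the stable manifold of a hyperbolic periodic orbit.

\begin{theorem}\label{gen}{\rm\bf (Density of stable manifolds).}
For every $f$ in a residual subset of $\Diff$, the stable manifolds of the
hyperbolic periodic orbits have dense union, and so do their unstable manifolds.
Moreover, for all $x\in M$ and $\epsilon>0$, one of these stable manifolds
contains a point $y$ with $d(x,y)<\epsilon$ and
$d_H(\Gamma_f(x),\Gamma_f(y))<\epsilon$.
\end{theorem}

One step of our proof draws on Liu's random version of Conley's theorem \cite{Liu}. A
chain of a cocycle there follows the base dynamics exactly and jumps only in the
fibre, with a tolerance that depends on the base point. The set reached by such
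chains is a random pre-attractor. Both features have analogues for $Df$ over $\Lambda$.
The pre-attractor argument shows that central directions can be steered at will.
A variable tolerance then gives a periodic orbit whose points are far apart
compared with the perturbation that creates it. This leaves enough room to lead
its stable manifold out to the orbit of $x$.

\section{Preliminaries}

In this section we fix notation and state the known results that we use. Let
$d=\dim M$, and fix $L\ge2$ with $\|Df^{\pm1}\|\le L/2$. For an invertible linear
map $A$ put $\m(A)=\|A^{-1}\|^{-1}$. For a function $\phi$ put
$S_k\phi=\sum_{0\le i<k}\phi\circ f^i$. Tangent spaces at nearby points are
identified by parallel transport.

\begin{definition}\rm
An invariant splitting $E\oplus F$ of constant dimensions over an invariant set
is {\em dominated} if, for some $k\ge1$, we have
$\|Df^k|E_x\|\le\frac12\m(Df^k|F_x)$ at every point of the set. It is
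{\em nontrivial} if both bundles are nonzero.
\end{definition}

A dominated splitting is continuous and extends to the closure of the set. Every
compact invariant set has a finest dominated splitting
$E_1\oplus\dots\oplus E_h$, in which no $E_i$ has a nontrivial dominated
splitting. See \cite[Appendix B]{BDV}.

\begin{definition}\rm
Let $0<\beta\le\frac12$. A {\em fibre $\beta$-chain} over $x$ is a sequence of
nonzero vectors $v_k\in T_{f^k(x)}M$ such that
\[
|v_{k+1}-Df\,v_k|\le\beta\,|Df\,v_k| .
\]
Along such a chain $L^{-1}\le|v_{k+1}|/|v_k|\le L$.
\end{definition}

The first part of the next proposition is proved with a bump function. The second
part is Franks' lemma \cite{Fr}.

\begin{proposition}\label{bump}
There is a constant $C$ such that the following holds for all small $\eta>0$.\\
(i) Given finitely many small disjoint balls $B(z_i,r_i)$ and points $z_i'$ with
$d(z_i,z_i')\le\eta r_i$, there is a diffeomorphism that is $C\eta$-close to the
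identity in $C^1$, is the identity outside the balls, and maps each $z_i$ to
$z_i'$.\\
(ii) Let $(p_k)$ be a periodic orbit of a diffeomorphism $g$ near $f$, and let
$A_k:T_{p_k}M\to T_{p_{k+1}}M$ satisfy $\|A_k-Dg(p_k)\|\le\eta$. Then a
perturbation of $g$ of $C^1$-size at most $C\eta$, supported in any given
neighbourhood of the orbit, equals $\exp_{p_{k+1}}\circ A_k\circ\exp_{p_k}^{-1}$
near each $p_k$.
\end{proposition}

\begin{proposition}\label{conn}{\rm (Uniform Connecting Lemma \cite{Ha,WX,W1}).}
Let $Z$ be a compact set of non-periodic points of $f$, and let $\mathcal U$ be a
neighbourhood of $f$. There are a neighbourhood $\mathcal U_1$ of $f$ and numbers
$N\ge1$, $\kappa>1$, $\delta_0>0$ with the following property. Let
$f_1\in\mathcal U_1$, $d(z,Z)<\delta_0$, $0<\delta<\delta_0$, and put
\[
\Delta=\bigcup_{|k|\le N}f_1^k\big(\overline{B(z,\delta)}\big).
\]
Suppose that $x,y\notin\Delta$, and that the forward $f_1$-orbit of $x$ and the
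backward $f_1$-orbit of $y$ both meet $B(z,\delta/\kappa)$. Then there is
$g\in\mathcal U$, equal to $f_1$ outside $\Delta$, such that $y$ is on the
forward $g$-orbit of $x$. The $g$-orbit from $x$ to $y$ lies in the union of
$\Delta$ and the two $f_1$-orbit segments joining $x$ and $y$ to
$B(z,\delta/\kappa)$.
\end{proposition}

\begin{remark}\rm
Uniformity in $f_1$ is the result of \cite{W1}. It gives local uniformity in $z$,
by conjugating with diffeomorphisms near the identity, and then uniformity near
$Z$ by compactness. The last sentence of the proposition records how the
connecting orbit is built, see \cite{Cr1}. We need it only for the estimates on
$d_H$.
\end{remark}

\begin{proposition}\label{sel}{\rm (Selgrade's Theorem \cite{Se},
\cite[Chapter 5]{CK}).}
Consider a continuous linear automorphism of a vector bundle that covers a
minimal homeomorphism of a compact metric space. If the induced map of the
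projective bundle has a pre-attractor which is neither empty nor the whole space,
then the bundle has a nontrivial dominated splitting.
\end{proposition}

The references treat flows, and the statement for maps follows by suspension.

Let $W^s_\delta(p)$ and $W^u_\delta(p)$ denote the points of the stable and
unstable manifolds of $p$ whose forward, respectively backward, orbits stay
$\delta$-close to that of $p$.

\begin{definition}\rm
A minimal set $\Lambda$ has {\em property} (H) if there are hyperbolic periodic
points $o_n$ converging to a point of $\Lambda$, whose orbits accumulate only on
$\Lambda$, such that for each $\delta>0$ we have
$W^s_\delta(o_n)\cap W^u_\delta(o_{n'})\ne\emptyset$ for all large $n,n'$.
\end{definition}

This property is the same for $f$ and $f^{-1}$. A hyperbolic minimal set has it,
by the shadowing lemma.

\begin{proposition}\label{liao}{\rm (Liao's Selecting Lemma \cite{Li,W2}).}
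Let $\Lambda$ be a minimal set with a nontrivial invariant splitting
$T_\Lambda M=E\oplus F$ such that $\|Df|E_x\|\le\frac12\m(Df|F_x)$ on $\Lambda$.
Put $\phi=\log\|Df|E\|$. Suppose that there are $b,c\in\Lambda$ and $a>0$ with
$S_k\phi(b)\ge0$ and $S_k\phi(c)\le-ak$ for all $k\ge1$. Then $\Lambda$ has
property {\rm (H)}.
\end{proposition}

\begin{remark}\rm
The general lemma asks for a point like $c$ in certain $\omega$-limit sets. Here
all of these sets equal $\Lambda$. The lemma gives periodic points at which $E$
is contracted in the future and $F$ in the past, at uniform rates. Their local
invariant manifolds therefore have uniform size, which yields (H).
\end{remark}

Finally, we recall two standard facts about a continuous function $\phi$ on a
compact invariant set. For each invariant probability $\mu$ there is a point at
which $S_k\phi\ge k\int\phi\,d\mu$ for all $k\ge1$. If $\int\phi\,d\mu\le0$ for
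all ergodic $\mu$, then $\limsup_k\frac1k\max S_k\phi\le0$.

\section{Proof of the main result}

In lemmas \ref{tri}--\ref{capture}, $\Lambda$ is an infinite minimal set of $f$.
We first isolate the case that the connecting lemma alone does not cover.

\begin{lemma}\label{tri}
If $\Lambda$ does not have property {\rm (H)}, then it has a dominated splitting
$E^s\oplus E^c\oplus E^u$, where $E^s$ and $E^u$ may be zero, such that:\\
(i) $E^c$ is nonzero and has no nontrivial dominated splitting;\\
(ii) for every ergodic measure on $\Lambda$, the smallest Lyapunov exponent along
$E^c$ is $\le0$ and the largest is $\ge0$.
\end{lemma}

\begin{proof}
Let $E_1\oplus\dots\oplus E_h$ be the finest dominated splitting, and put
$F_i=E_1\oplus\dots\oplus E_i$. Suppose that an ergodic measure has only negative
exponents along $F_i\ne0$. For large $k$, the function $\phi=\log\|Df^k|F_i\|$
has negative integral. The set $\Lambda$ is a finite disjoint union of
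$f^k$-minimal sets, and the integral over one of them, say $\Lambda_0$, is
negative. So $\Lambda_0$ contains a point $c$ as in proposition \ref{liao}, for
the map $f^k$.

If $i=h$, a small ball about $c$ is contracted exponentially. Since $c$ is
recurrent, $\Lambda$ then contains a periodic sink, which is impossible. Thus
$i<h$. If another ergodic measure had a non-negative exponent along $F_i$, its
restriction to $\Lambda_0$ would give $\phi$ a non-negative integral. We would
get a point $b$, and proposition \ref{liao} would give (H). Hence all ergodic
measures have only negative exponents along $F_i$.

Now let $i\ge0$ be the largest index with this last property. Then $i<h$. Put
$E^s=F_i$ and $E^c=E_{i+1}$, and let $E^u$ be the sum of the remaining bundles.
By the above, every ergodic measure has a non-negative exponent along $E^c$.
Suppose that one of them had only positive exponents along $E^c$. By the same
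argument for $f^{-1}$, all of them would have only positive exponents along
$E^c\oplus E^u$. Then $\Lambda$ would be hyperbolic and would have (H).
\end{proof}

Until the end of lemma \ref{capture} we work with this splitting. We fix a small
$\beta>0$, to be specified in lemma \ref{capture}. The letter $C$ denotes
constants that depend only on $f$ and $\Lambda$. The letter $K$ denotes constants
that may also depend on $\beta$, {\em but on no later choice}.

\begin{lemma}\label{steer}
There is $N_0$ such that, for all $x\in\Lambda$, any nonzero vector of
$E^s_x\oplus E^c_x$ is joined to any given line of $E^c_{f^{N_0}(x)}$ by a fibre
$\beta$-chain.
\end{lemma}

\begin{proof}
The first jump can create a central component of relative size comparable to
$\beta$. By domination, after a bounded number of steps one more jump removes the
$E^s$ component. So it suffices to join any two lines of $E^c$ in a uniform time,
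with jumps of angle at most $\beta$.

Let $\mathbb P_x$ be the projective space of $E^c_x$. Let $\hat f$ be the induced
map, which is $L^2$-Lipschitz on fibres, and put $\beta'=\beta/L^2$. Given a line
in $\mathbb P_x$, let $R_k\subset\mathbb P_{f^k(x)}$ be the compact set of lines
reached from it in exactly $k$ steps. Then
\begin{equation}\label{reach}
R_{k+1}\ \text{contains the closed $\beta$-neighbourhood of}\ \hat f(R_k).
\end{equation}
If $R_n$ is not the whole fibre, then for each $k<n$
\begin{equation}\label{proper}
\text{some point of $\mathbb P_{f^k(x)}$ is at distance $\ge\beta'$ from $R_k$.}
\end{equation}

Suppose that this happens with arbitrarily large $n$. Let $\Omega$ be the set of
pairs $\zeta=(x,(R_k)_{k\in\mathbb Z})$, where $x\in\Lambda$ and the $R_k$ are
nonempty compact sets satisfying (\ref{reach}) and (\ref{proper}) for all $k$. It
is compact in the product of the Hausdorff topologies. It is nonempty, as we see
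by centring longer and longer finite sequences and passing to a limit. Let
$\Omega_0$ be a minimal set of the shift on $\Omega$, and regard $Df|E^c$ as a
cocycle over $\Omega_0$. The open set
\[
U=\{(\zeta,\ell):\ \zeta\in\Omega_0,\ d(\ell,R_0)<\beta'\}
\]
is nonempty. It is not the whole projective bundle, by (\ref{proper}), and it is
a pre-attractor, by (\ref{reach}). Proposition \ref{sel} gives a nontrivial
dominated splitting over $\Omega_0$. In particular $E^c$ has one over some orbit
of $\Lambda$, and hence over its closure $\Lambda$. This contradicts lemma
\ref{tri}.
\end{proof}

We now introduce the variable tolerances. Put $\gamma=\beta/4$ and
\[
\phi_-=\frac1{N_1}\log\m(Df^{N_1}|E^c),\qquad
\phi_+=\frac1{N_1}\log\|Df^{N_1}|E^c\| .
\]
Here $N_1>N_0$ is chosen so that $2N_0\log L\le\gamma N_1$ and
\[
\frac1{N_1}\log\|Df^{N_1}|E^s\|\le\phi_--2\gamma,\qquad
\frac1{N_1}\log\m(Df^{N_1}|E^u)\ge\phi_++2\gamma .
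\]
Domination makes this possible when $\beta$ is small. Cut $[0,k]$ into blocks of
length $N_1$, and average the logarithms over the $N_1$ positions of the first
cut. This gives, on $\Lambda$ and for all $k\ge0$,
\begin{align}
\m(Df^k|E^c)&\ge K^{-1}e^{S_k\phi_-}, &
\|Df^k|E^c\|&\le Ke^{S_k\phi_+},\label{centre}\\
\|Df^k|E^s\|&\le Ke^{S_k\phi_--2\gamma k}, &
\m(Df^k|E^u)&\ge K^{-1}e^{S_k\phi_++2\gamma k}.\label{strong}
\end{align}
By lemma \ref{tri} (ii), every ergodic measure $\mu$ on $\Lambda$ satisfies
$\int\phi_-\,d\mu\le0\le\int\phi_+\,d\mu$. Therefore
\begin{equation}\label{sums}
S_k\phi_-\le\gamma k/2+K,\qquad S_k\phi_+\ge-\gamma k/2-K .
\end{equation}

\begin{definition}\rm
A continuous function $\rho:M\to(0,\infty)$ is an {\em admissible tolerance} if
\begin{equation}\label{adm}
\phi_--\gamma\le\log\rho\circ f-\log\rho\le\phi_++\gamma\quad\text{on }\Lambda .
\end{equation}
For $v\in T_xM$ we write $\|v\|_\rho=|v|/\rho(x)$.
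\end{definition}

On $\Lambda$ we then have $L^{-1}\le\rho\circ f/\rho\le L$. The ratio
$\max\rho/\min\rho$ may be very large, and it is essential that the next lemma
does not depend on it.

\begin{lemma}\label{contract}
Let $\rho$ be an admissible tolerance, let $x\in\Lambda$ and let $k\ge0$.\\
(i) If $v\in E^s_x$, then $\|Df^kv\|_\rho\le Ke^{-\gamma k}\|v\|_\rho$. If
$v\in E^u_x$, then $\|Df^{-k}v\|_\rho\le Ke^{-\gamma k}\|v\|_\rho$.\\
(ii) If $k\ge N_0$, any nonzero $v_0\in E^s_x\oplus E^c_x$ is joined to any given
line of $E^c_{f^k(x)}$ by a fibre $2\beta$-chain with
$\|v_k\|_\rho\le Ke^{-\gamma k}\|v_0\|_\rho$.
\end{lemma}

\begin{proof}
Part (i) follows from (\ref{strong}) and (\ref{adm}).

For (ii), consider first a block of length $N_1$ starting at $y\in\Lambda$. Let
$\ell\subset E^c_y$ be a line most contracted by $Df^{N_1}$. Use lemma
\ref{steer} to reach $Df^{N_0}\ell$, and then follow $Df$. Over the block, the
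length of the vector is multiplied by at most
\[
L^{2N_0}\,\m(Df^{N_1}|E^c_y)\le e^{N_1(\phi_-(y)+\gamma)} .
\]
Now start at $v_0$ and follow $Df$ for $p<N_1$ steps. Then use as many such
blocks as fit before time $k-N_0$, follow $Df$ until that time, and steer to the
given line. For the best choice of $p$, which is at least as good as the average,
we get a fibre $\beta$-chain with
$|v_k|\le Ke^{S_k\phi_-(x)+\gamma k}|v_0|$. By (\ref{adm}),
$\|v_k\|_\rho\le Ke^{2\gamma k}\|v_0\|_\rho$. Finally replace $v_i$ by
$(1-\beta)^iv_i$. The result is a fibre $2\beta$-chain, and
$(1-\beta)^k\le e^{-4\gamma k}$.
\end{proof}

The next lemma is a dual form of the linear algebra behind the closing lemma
\cite{Pu,Mai}. We prove it because we need the bound on the number of terms.

\begin{lemma}\label{norms}
Let $\nu_0,\nu_1,\dots$ be norms on a real vector space $V$ of finite positive
dimension, and let $q\ge1$ be an integer. There are a set $J$ of at most
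$q\dim V$ indices and numbers $r_l>0$, $l\in J$, such that
\begin{equation}\label{flat}
\max_{l\in J}r_l\nu_l(\xi)<\frac2q\sum_{l\in J}r_l\nu_l(\xi)
\quad\text{for all }\xi\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $\dim V$. Fix a unit sphere in $V$, and rescale each $\nu_l$
to have maximum $1$ on it. A subsequence converges uniformly on the sphere to a
seminorm $\nu\ne0$. If $\nu$ is a norm, take $q$ late indices of the subsequence,
with $r_l=1$.

Otherwise, the induction hypothesis on $\ker\nu$ gives a set $J_0$ and weights.
The sum $\Sigma_0=\sum_{J_0}r_l\nu_l$ is a norm on $V$. Let $X$ be the set of
unit vectors at which (\ref{flat}) fails for $J_0$. It is compact and disjoint
from $\ker\nu$, so $R\nu>\Sigma_0$ on $X$ for some $R>0$. Add $q$ new late
indices of the subsequence, each with weight $R$, and let $\Sigma_1$ be the sum
of the new terms. On the sphere, each new term is as close as we wish to
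$\Sigma_1/q$, so it is less than $\frac2q(\Sigma_0+\Sigma_1)$. The old terms
satisfy the required inequality off $X$. On $X$ they are at most
$\Sigma_0<\frac2q\Sigma_1$.
\end{proof}

\begin{lemma}\label{spread}
For each integer $q\ge1$ there are an admissible tolerance $\rho$ and an integer
$n\ge1$ such that every $v\in T_xM$, $x\in\Lambda$, can be written as
\begin{equation}\label{dec}
v=\sum_{|l|\le n}Df^{-l}e_l,\qquad e_l\in T_{f^l(x)}M,\qquad
\|e_l\|_\rho\le\frac Kq\|v\|_\rho ,
\end{equation}
with at most $dq+2$ nonzero terms.
\end{lemma}

\begin{proof}
For $z\in\Lambda$ let $B_l(z)=\{v\in E^c_z:|Df^lv|\le1\}$. Apply lemma
\ref{norms} to the support functions of these convex bodies at one point of
$\Lambda$. The inequality is strict, so for all $z$ in a nonempty open subset of
$\Lambda$,
\begin{equation}\label{mink}
r_jB_j(z)\subset\frac2q\sum_{l\in J}r_lB_l(z),\qquad j\in J .
\end{equation}
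Let $\chi\ge0$ be a nonzero continuous function on $\Lambda$ supported in this
open set, and put $\rho_0=\max_{j\in J}r_j\,\chi\circ f^{-j}$.

Suppose that $v\in E^c_x$ and $|v|\le\rho_0(x)=r_j\chi(z)$, where $z=f^{-j}(x)$.
Applying (\ref{mink}) to $Df^{-j}v$, we write $v$ as a sum of iterates of vectors
based at the points $f^l(z)$, $l\in J$. Their lengths are at most
$\frac2qr_l\chi(z)\le\frac2q\rho_0(f^l(z))$.

Now define, for $x\in\Lambda$,
\[
\rho(x)=\sup_{k\ge0}\ \max\Big\{
\rho_0(f^{-k}x)\,e^{S_k(\phi_--\gamma)(f^{-k}x)},\
\rho_0(f^kx)\,e^{-S_k(\phi_++\gamma)(x)}\Big\}.
\]
By (\ref{sums}) the terms tend to zero uniformly, and by minimality $\rho$ is
bounded away from zero. So $\rho$ is the maximum of finitely many of these terms.
It is thus continuous, and we extend it to a positive continuous function on $M$.
Since $\phi_-\le\phi_+$, comparison term by term gives
\[
\rho(fx)\ge e^{\phi_-(x)-\gamma}\rho(x),\qquad
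\rho(x)\ge e^{-\phi_+(x)-\gamma}\rho(fx).
\]
Hence $\rho$ is admissible.

Let $v\in E^c_x$ with $|v|=\rho(x)$. By (\ref{centre}), the term that attains the
maximum gives a bounded $k\in\mathbb Z$ with $|Df^kv|\le K\rho_0(f^kx)$.
Decomposing $Df^kv$ as above and using $\rho_0\le\rho$, we obtain (\ref{dec})
with at most $dq$ terms. For $v\in E^s$ or $v\in E^u$, one term with $l=n$ or
$l=-n$ suffices when $n$ is large, by lemma \ref{contract} (i). The projections
onto the three bundles are bounded, so the lemma follows.
\end{proof}

From now on $t>0$ is a small scale, always chosen last. The symbols $O(t)$ and
$o(t)$ may depend on all earlier choices, including $\rho$, and are otherwise
uniform. A {\em cycle} is a family of points $(p_k)$,
$k\in\mathbb Z/\tau\mathbb Z$, and its {\em errors} are the vectors
$\mathrm{err}_k=\exp_{p_k}^{-1}f(p_{k-1})$.

Suppose that a cycle lies within $O(t)$ of $\Lambda$ and has errors $O(t)$. Then
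each stretch of bounded length lies within $O(t)$ of an orbit segment of
$\Lambda$. Along such a stretch we may linearize $f$ and apply the preceding
lemmas, at a cost $o(t)$ for vectors of size $O(t)$. Also $\tau\to\infty$ as
$t\to0$, because $\Lambda$ has no periodic point.

\begin{lemma}\label{cycle}
For each $\sigma>0$ there is an admissible tolerance $\rho$ such that, for all
small $t$, there is a cycle within $O(t)$ of $\Lambda$ that contains a point of
$\Lambda$ and satisfies
\begin{equation}\label{sep}
\|\mathrm{err}_k\|_\rho\le\sigma t,\qquad
d(p_k,p_l)\ge t\rho(p_k)\quad\text{for }k\ne l .
\end{equation}
\end{lemma}

\begin{proof}
Take $\rho$ and $n$ from lemma \ref{spread}, with $q$ to be chosen, and put
$s=dq+2$. We describe an operation, and then show that it can be repeated without
accumulating errors.

(i) {\em Spreading an error.} Consider a cycle within $O(t)$ of $\Lambda$, with
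errors $O(t)$, and a vector $v\in T_{p_0}M$ with $\|v\|_\rho\le L^2t$. Decompose
$v$ as in (\ref{dec}), and move $p_k$ to $\exp_{p_k}u_k$, where
\[
u_k=-\sum_{l\le k}Df^{k-l}e_l\quad(-n\le k<0),\qquad
u_k=\sum_{l>k}Df^{k-l}e_l\quad(0\le k<n).
\]
The other points stay fixed, that is, $u_k=0$ for them. We have
$Df\,u_{k-1}-u_k=e_k$ for $0<|k|\le n$, and $Df\,u_{-1}-u_0=e_0-v$. So the
operation removes $v$ from $\mathrm{err}_0$ and adds vectors of $\rho$-norm at
most $Kt/q$ to at most $s$ errors. Apart from this, it affects only the indices
$|k|\le n$, where it changes the errors by $o(t)$ and the points by $O(t)$.

We attach two counters to each index. At each operation, the counter $a_k$
increases by one if $e_k\ne0$, and the counter $b_k$ increases by one if
$|k|\le n$. Put
\[
\Phi=\frac1s\sum_k\Big(\big(\tfrac32\big)^{a_k}-1\Big)
+\frac1{2n+1}\sum_k\Big(\big(\tfrac32\big)^{b_k}-1\Big).
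\]
One operation replaces $\Phi$ by at most $\frac32\Phi+1$.

(ii) {\em Cutting.} We construct cycles of decreasing length that satisfy
\begin{equation}\label{inv}
\Phi\le4,\qquad
\|\mathrm{err}_k\|_\rho\le a_k\frac{Kt}q+b_k\,o(t),\qquad
d(p_k,\Lambda)\le b_k\,O(t).
\end{equation}
The first inequality implies
\begin{equation}\label{count}
\big(\tfrac32\big)^{a_k}\le4s+1,\qquad \big(\tfrac32\big)^{b_k}\le8n+5,\qquad
\#\{k:b_k>0\}\le16n+8 .
\end{equation}
So the estimates in (i) are uniform over all these cycles, however many cuts are
made.

To begin, take $z\in\Lambda$ and $j\ge1$ with $d(z,f^j(z))<t\rho(z)$. The cycle
$f(z),\dots,f^j(z)$ has just one nonzero error. Set all counters to zero and
spread this error. The result satisfies (\ref{inv}).

Suppose that a cycle satisfies (\ref{inv}) and has $d(p_i,p_j)<t\rho(p_i)$ for
some $i\ne j$. Cut it into the two cycles $p_{i+1},\dots,p_j$ and
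$p_{j+1},\dots,p_i$. Each point keeps its counters. Since $\Phi$ is additive, one
of the two cycles has $\Phi\le2$, and we keep that one. Only the error at its
first point has changed, and it has changed by a vector $v$ with
$\|v\|_\rho\le L^2t$. Spread $v$. Afterwards $\Phi\le\frac32\cdot2+1=4$, so
(\ref{inv}) holds again.

(iii) The process stops, because the length decreases. The final cycle satisfies
the second inequality of (\ref{sep}). By (\ref{inv}) and (\ref{count}), its
errors have $\rho$-norm at most
\[
\frac{K\log(4dq+9)}q\,t+o(t).
\]
This is less than $\sigma t$ if we take $q$ large and then $t$ small. For small
$t$ the length of the cycle exceeds $16n+8$. Hence some $b_k$ vanishes, and the
corresponding point lies in $\Lambda$.
\end{proof}

We can now bring a stable manifold close to the orbit of $x$, where closeness is
measured relative to the distance from the periodic orbit.

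\begin{lemma}\label{capture}
Let $\mathcal U_1$ be a neighbourhood of $f$, and let $W$ be a neighbourhood of
$\Lambda$. There is $f_1\in\mathcal U_1$, equal to $f$ outside $W$, with a
hyperbolic periodic orbit $P\subset W$.

Suppose in addition that $x\notin\Lambda$, $\Lambda\subset\omega(x)$ and
$0<\alpha\le\frac12$. Then $f_1$ can be chosen so that there are $j\ge0$ and
$z\in W^s(P,f_1)$, with forward orbit in $W$, satisfying
\[
f_1^i(x)=f^i(x)\quad(0\le i\le j),\qquad
d(f^j(x),z)<\alpha\,d(z,P).
\]
The distance $d(z,P)$ can be made arbitrarily small.
\end{lemma}

\begin{proof}
We choose in turn small numbers $\beta$, $r$ and $\sigma$, with
$\sigma\le\beta r$. Then we take $\rho$ from lemma \ref{cycle}, and finally $t$
and the cycle $P=(p_k)$, of length $\tau$. Put
\[
T=\bigcup_kB(p_k,rt\rho(p_k)).
\]
These balls are disjoint. All perturbations below are supported within $O(t)$ of
$\Lambda$, and hence in $W$.

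(i) {\em Closing.} By proposition \ref{bump} (i), some diffeomorphism $h_1$
supported in $T$ moves each $p_k$ to $f^{-1}(p_{k+1})$ and is $C\sigma/r$-close
to the identity. Then $g_1=f\circ h_1$ is $C\beta$-close to $f$ and has $P$ as a
periodic orbit. Proposition \ref{bump} (ii) makes $P$ hyperbolic, which proves
the first assertion. For the second we continue with $g_1$.

(ii) {\em The incoming vector.} Since $P$ meets $\Lambda\subset\omega(x)$, the
$f$-orbit of $x$ enters $T$. Let $j_0$ be the first time at which it does. We
have $j_0\to\infty$ as $t\to0$, because $x\notin\Lambda$. Let $m\ge1$ be an
integer, to be chosen depending only on $\beta$. Number the cycle so that
$f^{j_0}(x)=\exp_{p_m}v$ with $\|v\|_\rho<rt$, and write
$f^{j_0-m}(x)=\exp_{p_0}w_0$. By (\ref{sep}),
\[
\|w_0-Df^{-m}v\|_\rho\le mL^{2m}\sigma t+o(t).
\]
By lemma \ref{contract} (i), the $E^u$ component of $Df^{-m}v$ has $\rho$-norm at
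most $Ke^{-\gamma m}rt+o(t)$. On the other hand $\|w_0\|_\rho\ge rt$, because
$f^{j_0-m}(x)\notin T$. Choose $m$ with $Ke^{-\gamma m}\le\beta/3$, and require
that $mL^{2m}\sigma\le\beta r/3$. Then $w_0$ is within $\beta|w_0|$ of
$E^s\oplus E^c$, and
\begin{equation}\label{w0}
0<\|w_0\|_\rho\le2L^{2m}rt .
\end{equation}

(iii) {\em A contracting track.} Choose $N_2\ge N_0$ so that the factor in lemma
\ref{contract} (ii) is at most $\frac18$ for $k\ge N_2$. Cut the cycle into
blocks with lengths in $[N_2,2N_2]$, the first one starting at $p_0$. At the
start of each block fix a line of $E^c$, taken from a nearest point of $\Lambda$.

Starting with the projection of $w_0$ to $E^s\oplus E^c$, apply lemma
\ref{contract} (ii) block after block, always aiming at the next chosen line.
From the second block on, use the same chain, up to a scalar, at every passage
through a given block. Since the blocks have bounded length, transport from
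$\Lambda$ to the cycle causes only relative errors $o(1)$. We obtain nonzero
vectors $w_k\in T_{p_k}M$, $k\ge0$, with
\begin{equation}\label{track}
|w_{k+1}-Df(p_k)w_k|\le C\beta|w_k| .
\end{equation}
The $\rho$-norm is divided by at least $4$ across each block, and it varies by a
factor at most $K$ inside a block. So by (\ref{w0}) we can choose $r$, depending
only on $\beta$, such that
\begin{equation}\label{small}
\|w_k\|_\rho\le t/10\quad\text{for all }k\ge0 .
\end{equation}
From the second block on, $w_{k+\tau}=\lambda w_k$ for a fixed $\lambda$ with
$0<|\lambda|\le\frac14$. For small $t$ there are many blocks, so
$|w_{k+\tau}|\le|w_k|/4$ holds in the first block as well.

Put $z_k=\exp_{p_k}w_k$ and $D_k=B(z_k,\alpha|w_k|)$. By (\ref{sep}),
(\ref{small}) and the last inequality, we have $d(z_k,P)=|w_k|$, and the balls
$D_k$, $k\ge0$, are disjoint from each other and from $P$.

(iv) {\em Turning the track into an orbit.} By (\ref{track}), there are linear
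maps $A_k$, $0\le k<\tau$, within $C\beta$ of $Df(p_k)$, with
$A_kw_{k+\tau}=w_{k+\tau+1}$. Their product has the eigenvector $w_\tau$, with
eigenvalue $\lambda$. We make the product hyperbolic by multiplying $A_0$, on the
orthogonal complement of $w_\tau$, by a scalar close to $1$. Proposition
\ref{bump} (ii) gives $g_2$, equal to $f$ outside $T$ and $C\beta$-close to $f$,
which acts as $A_k$ near $p_k$. By (\ref{track}) and the mean value inequality,
\[
d(z_k,g_2^{-1}(z_{k+1}))\le C\beta|w_k| ,
\]
and the left side vanishes for large $k$. So there is $h_2$, supported in
finitely many of the $D_k$ and $C\beta/\alpha$-close to the identity, such that
$f_1=g_2\circ h_2$ maps each $z_k$ to $z_{k+1}$. Thus all the $z_k$ lie in
$W^s(P,f_1)$. The map $f_1$ is $C\beta/\alpha$-close to $f$, and we choose
$\beta$ so that this implies $f_1\in\mathcal U_1$.

Finally, $f^{j_0-m}(x)=z_0\in D_0$. Let $j\le j_0-m$ be the first time at which
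$f^j(x)$ lies in some $D_k$, and put $z=z_k$. Before time $j$ the orbit avoids
$T$ and all these balls, so it is also an orbit of $f_1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
In each case below, the perturbation is supported in an arbitrarily small
neighbourhood of a compact subset of $\omega(x)$. We distinguish three cases.

Case 1: $\Lambda$ is a periodic orbit. It is hyperbolic. If $x\in W^s(\Lambda)$,
take $g=f$. Otherwise the orbit of $x$ makes arbitrarily long finite visits to a
small neighbourhood of $\Lambda$. A limit of the entry points is a point
$z\in\omega(x)\cap W^s(\Lambda)\setminus\Lambda$. Apply proposition \ref{conn}
with $Z=\{z\}$, $f_1=f$, $y=f^{N+1}(z)$ and $\delta$ small. The set $\Delta$
avoids $x$ and $\Gamma_f(y)$, so $x\in W^s(\Lambda,g)$.

Case 2: $\Lambda$ is infinite and $x\notin\Lambda$. Take the data of proposition
\ref{conn} for $Z=\Lambda$, and a small neighbourhood $W$ of $\Lambda$.

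Suppose first that $\Lambda$ has property (H), and let $z=\lim o_n$. Let $P$ be
the orbit of $o_n$, for one large $n$. Taking backward iterates of the
intersection points in (H), we find points of $W^s(P)$ arbitrarily close to $z$
whose forward orbits lie in $W$. The orbit of $x$ also accumulates at $z$. Put
$f_1=f$, and take $\delta$ so small that $\Delta$ avoids $P$ and $x$.

If $\Lambda$ does not have property (H), apply lemma \ref{capture} with
$\alpha=1/(2\kappa)$, and put $\delta=d(z,P)/2$. The set $\Delta$ avoids $P$,
because $P$ is invariant under $f_1$. It avoids $x$ if $W$ and $\delta$ are
small.

In both situations, $B(z,\delta/\kappa)$ meets the forward $f_1$-orbit of $x$ and
contains a point of $W^s(P,f_1)$ with forward orbit in $W$. A late iterate $y$ of
that point has its whole forward orbit outside $\Delta$. Proposition \ref{conn}
gives $g\in\mathcal U$ with $x\in W^s(P,g)$.

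In cases 1 and 2, the last sentence of proposition \ref{conn} shows that
$\Gamma_g(x)$ lies in the $\epsilon$-neighbourhood of $\Gamma_f(x)$. Conversely,
the forward $f$-orbit of $x$ is disjoint from the orbit of $z$ in case 1, and
from $\Lambda$ in case 2. So we can keep unchanged an initial segment of it that
is $\epsilon$-dense in $\Gamma_f(x)$. This gives the estimate on $d_H$.

Case 3: $\Lambda$ is infinite and $x\in\Lambda$. Then $\Gamma_f(x)=\Lambda$. By
property (H), or by the first assertion of lemma \ref{capture}, there are
$g_n\to f$ with hyperbolic periodic orbits $P_n$ accumulating only on $\Lambda$.
Any Hausdorff limit of the $P_n$ is $f$-invariant, so $P_n\to\Lambda$. Choose
diffeomorphisms $h_n\to\mathrm{id}$ with $x\in h_n(P_n)$, and take
$g=h_n\circ g_n\circ h_n^{-1}$ for large $n$.
\end{proof}

\begin{proof}[Proof of theorem \ref{gen}]
Let $\mathcal K$ be the space of nonempty compact subsets of $M$, and let $V$ run
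through a countable base of $M\times\mathcal K$. Let $\mathcal O_V$ be the set of
$f$ for which some point $y$ in the stable manifold of a hyperbolic periodic
orbit has $(y,\Gamma_f(y))\in V$. This set is open, because local stable
manifolds vary continuously. So the Kupka--Smale diffeomorphisms that lie on the
boundary of no $\mathcal O_V$ form a residual set $\mathcal R$.

Let $f\in\mathcal R$ and $(x,\Gamma_f(x))\in V$. Theorem \ref{main} gives
$f\in\overline{\mathcal O_V}$, and hence $f\in\mathcal O_V$. This proves the
assertions on stable manifolds. For unstable manifolds, require also that
$f^{-1}\in\mathcal R$.
\end{proof}

\section{Two simple examples}

The first example shows that the Kupka--Smale property alone does not give the
conclusion of theorem \ref{gen}. The second shows why the tolerance must be
allowed to vary.

\begin{example}\rm
Let $s\in[-1,1]$ be the height on the sphere $S^2$. Let $f$ be the time-one map
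of $\dot s=-s^2(1-s^2)$, composed with an irrational rotation about the vertical
axis. The only periodic points are a hyperbolic source at the north pole and a
hyperbolic sink at the south pole. A point $x$ with $0<s<1$ is not chain
recurrent and converges to the equator $\Lambda$. So the stable manifolds of the
periodic points miss an open set.

Here $E^c=T_\Lambda S^2$, and $Df$ is an isometry on this bundle. In lemma
\ref{spread} we can take $\rho=1$ and $e_l=Df^lv/q$ for $0\le l<q$. Theorem
\ref{main} creates a periodic orbit near the equator to which $x$ converges.
\end{example}

\begin{example}\rm
Consider the sequence of linear maps of $\mathbb R$ that multiply by $\frac12$ up
to time $0$ and by $2$ afterwards. It models the direction normal to a tangency
between a stable and an unstable manifold. For $v=1$ at time $0$, the
decomposition (\ref{dec}) reads
\[
1=\sum_l2^{-|l|}e_l .
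\]
Some $|e_l|$ is then at least $\frac13$, however many terms are allowed. So a
constant tolerance cannot make the jumps small. For a tolerance equal to $2^l$ at
the times $0\le l<q$, the jumps $e_l=2^l/q$ have relative size $1/q$.
\end{example}

\section{Some discussions}

Theorem \ref{gen} has two immediate consequences for generic $f$. First, the set
of points whose $\omega$-limit set contains no periodic point has empty interior.
In particular the aperiodic chain classes, even taken all together, attract no
open set. Second, if the forward iterates of $f$ are equicontinuous on an open
set, then an open and dense part of that set is attracted to periodic sinks. The
reason is that equicontinuity fails on the stable manifold of a saddle or a
source. So there are no wandering domains of Denjoy type, in any dimension.

From \cite{Liu} we have taken a construction, and we use none
of its theorems. In lemma \ref{steer} the sets reached by fibre chains form a
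pre-attractor that varies with the base point. We adjoin these sets to the base,
which avoids questions of measurability and lets us apply Selgrade's theorem.
Variable tolerances also appear, on noncompact spaces, in the earlier work of
Hurley \cite{Hu}.

Several other steps have well-known ancestors. Exchanging directions in the
absence of domination is an idea of Ma\~n\'e, developed in \cite{BDP,BV}. The use
of Liao's lemma to isolate a central bundle follows \cite{Cr2}. Spreading a jump
along an orbit is Pugh's idea \cite{Pu}, and cutting at close returns is central
in \cite{Ha}. What we add is the class of admissible tolerances, which serves
both for spreading errors and for contracting vectors, together with lemmas
\ref{cycle} and \ref{capture}.

Finally we note the limits of the results. They concern the $C^1$ topology only.
The periodic orbit in theorem \ref{main} is close to a prescribed minimal subset
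of $\omega(x)$, and we do not claim that it can be made Hausdorff close to all of
$\omega(x)$. Hyperbolicity of the periodic orbits of $f$ is used only in case 1
of the proof. Thus theorem \ref{main} holds for an arbitrary $f$ whenever
$\Lambda$ is not a non-hyperbolic periodic orbit.

\end{document}
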